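\documentclass[a4paper,11pt]{article}
\usepackage{mathrsfs,amsfonts,amsmath,amssymb,amsthm,enumerate,a4wide}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corollaryst}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}

\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\asdim}{asdim}
\newcommand{\Csph}{\mathscr C_{\mathrm{sph}}}
\newcommand{\Cc}{\overline{\mathscr C}}
\newcommand{\Rsph}{\mathrm{Res}_{\mathrm{sph}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
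\newcommand{\PR}{\mathbf P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}

\title{Finite-dimensional amenability of actions\\ on the boundary of a building}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
L\'ecureux proved that a group acting properly on a building acts amenably on its combinatorial compactification. For a discrete group and a locally finite building, we show that this amenability is finite-dimensional: the dimension of the action is at most the asymptotic dimension of the Weyl group, with equality in the cocompact case. It follows that all such groups, among them the Kac--Moody groups over finite fields, satisfy the Farrell--Jones conjecture. For an arbitrary action on an arbitrary building, we prove that the action on the compactification is amenable exactly when the stabilisers of spherical residues are amenable.
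\end{abstract}

\section*{Introduction}

An action of a discrete group $\Gamma$ on a compact space $Y$ is amenable if there are almost equivariant continuous maps from $Y$ to the set $\PR(\Gamma)$ of probability measures on $\Gamma$. The supports of these measures may be arbitrarily large. This is harmless for the Novikov conjecture, but the computation of the algebraic $K$- and $L$-theory of group rings calls for a bound. Given a family $\cF$ of subgroups, the action is \emph{$N$-$\cF$-amenable} \cite{Ba} if there are almost equivariant continuous maps from $Y$ to the probability measures with at most $N+1$ atoms on a $\Gamma$-set with stabilisers in $\cF$. When $\cF$ consists of amenable groups, this implies amenability.

Caprace and L\'ecureux \cite{CL} attached to every building $X$ a space $\Csph(X)$, which is compact when $X$ is locally finite. The main theorem of \cite{Le} says that a locally compact group acting properly on $X$ acts amenably on $\Csph(X)$. Our first result gives the finite-dimensional form of this theorem. We express it through an invariant $\dim(\Gamma,Y)$, see Definition \ref{def:dim}. It is a version of dynamic asymptotic dimension \cite{GWY} which tolerates infinite stabilisers, and it is modelled on the long thin covering dimension of Hirshberg and Wu \cite{HW}. From now on, $\cF$ is the family of groups having a locally finite normal subgroup with finitely generated virtually abelian quotient.

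\begin{thmA}
Let $\Gamma$ be a discrete group acting properly on a locally finite building $X$ with Weyl group $W$, and let $N=\asdim W$. Then
$$\asdim\Gamma\leqslant\dim(\Gamma,\Csph(X))\leqslant N,$$
and both inequalities are equalities if the action is cocompact. In particular, the action of $\Gamma$ on $\Csph(X)$ is $N$-$\cF$-amenable.
\end{thmA}

The number $N$ is finite \cite{Ja}. The upper bound requires no cocompactness, no bound on the thickness and no bound on the orders of finite subgroups. It is attained for every $W$, for instance by $\Gamma=W$. From the theorem we deduce a statement stronger than the Novikov conjecture obtained in \cite{Le}.

\begin{corollaryst}
A discrete group acting properly on a locally finite building satisfies the $K$- and $L$-theoretic Farrell--Jones conjectures with coefficients in additive categories. This applies to every minimal Kac--Moody group over a finite field.
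\end{corollaryst}

Our second result removes the properness assumption from the theorem of \cite{Le}. We use a space $\Cc(X)$ which is compact for every building, contains $\Csph(X)$, and equals it in the locally finite case.

\begin{thmB}
Let a locally compact group $G$ act continuously on a building $X$, and let $Y$ be a compact $G$-space. The action of $G$ on $\Cc(X)\times Y$ is amenable if and only if the stabiliser of every spherical residue acts amenably on $Y$. In particular, the action on $\Cc(X)$ is amenable if and only if these stabilisers are amenable.
\end{thmB}

\begin{corollaryst}
A discrete group acting on a building is exact if and only if the stabilisers of spherical residues are exact.
\end{corollaryst}

Theorem A becomes false if properness is weakened to amenability of the stabilisers (Example \ref{ex:proper}). We do not know whether it holds for actions with finite stabilisers on buildings which are not locally finite. Its optimality concerns the invariant $\dim$: the least $N$ for which the action is $N$-$\cF$-amenable can be smaller, as happens when $\Gamma\in\cF$.\\

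We turn to earlier work. Finite $\cF$-amenability of boundary actions was proved for hyperbolic groups in \cite{BLR} and for acylindrical actions on trees in \cite{Kn}. The Farrell--Jones conjecture is known for cocompact proper actions on buildings, as a case of the CAT(0) theorem \cite{BL,We}, and for $S$-arithmetic groups \cite{Ru}. A version for Hecke algebras of complete Kac--Moody groups is proved in \cite{BLW}. The result closest to Theorem B is due to Lescure \cite{Les}. For discrete groups acting on locally finite buildings, he deduces exactness, and amenability on the closure of the set of chambers, from the corresponding property of chamber stabilisers. For cube complexes, see \cite{GN}.

Our strategy is to construct two cocycles for the boundary action, one with values in $W$ and one with values in a virtually abelian group. A gallery along which either cocycle stays bounded is itself bounded, with linear control. For the first cocycle this is a form of the argument of Dymara and Schick \cite{DS}; see also \cite{BCGO} for linear control, and \cite{Les} for a related $W$-grading. The second cocycle comes from the trees of \cite{Ja}, which are also used in \cite{Le}. Theorem B then follows by averaging circumcentres. For Theorem A, we run the colouring algorithm of Cole and Vishkin \cite{CV,GPS} in the target of the second cocycle, and we treat stabilisers by Noetherian induction. The use of such algorithms in dynamics was developed by Bernshteyn \cite{Be}, and related dimension bounds for commuting maps appear in \cite{SWY}. The first cocycle lowers the resulting bound to $\asdim W$, by an argument adapted from \cite{CJMST}; see also \cite{Bo}.\\

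{\bf Structure of the paper.} Sections \ref{s:build} and \ref{s:bound} collect what we need about buildings and their boundaries. The cocycles are constructed in Section \ref{s:trees}. Section \ref{s:amen} discusses amenability and the dimension of an action, and Section \ref{s:light} bounds this dimension in terms of cocycles. Theorems A and B are proved in Section \ref{s:main}. The last section is devoted to the Farrell--Jones conjecture.

\section{Buildings}\label{s:build}

Our references are \cite{AB} and \cite{Da}. Throughout, $(W,S)$ is a Coxeter system with $S$ finite, and $X$ is a building of this type, seen as a set of chambers. The Weyl distance is $\delta$, the gallery distance is $d$, and $o$ is a base chamber. All actions preserve $\delta$. An action is \emph{continuous} if chamber stabilisers are open.

The Coxeter complex $\Sigma$ has $W$ as its set of chambers, and its half-apartments are called \emph{roots}. The union $[u,w]$ of the minimal galleries from $u$ to $w$ in $\Sigma$ is the intersection of the roots containing $u$ and $w$. The letter $C$ denotes constants which may change from line to line, but never depend on the variable $t$.

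\subsection{Projections}

Let $\Rsph(X)$ be the set of spherical residues. If $R\in\Rsph(X)$ has type $J$ and $x\in X$, put $w_R(x)=\delta(\proj_R(x),x)$. For any $c\in R$, this is the shortest element of $W_J\delta(c,x)$. Its length is $d(x,R)$.

\begin{lemma}\label{lem:step}
Let $x\neq x'$ lie in a panel $\sigma$ of type $s$. Put $\epsilon=1$ if $\proj_\sigma(R)=\{x\}$, put $\epsilon=-1$ if $\proj_\sigma(R)=\{x'\}$, and put $\epsilon=0$ otherwise. Then
$$d(x',R)=d(x,R)+\epsilon,\qquad w_R(x')=w_R(x)s^\epsilon .$$
\end{lemma}

\begin{proof}
The residue $\proj_\sigma(R)$ consists of the chambers of $\sigma$ closest to $R$, and it is either a chamber or $\sigma$. This gives the first formula. Let $w=w_R(x)$. The coset attached to $x'$ is $W_Jw$ or $W_Jws$. By Deodhar's lemma, either these cosets coincide or $ws$ is shortest in its coset. Hence $w_R(x')\in\{w,ws\}$, and the length decides.
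\end{proof}

\subsection{Growth of orbits}

\begin{lemma}\label{lem:growth}
Let a finitely generated group $\Gamma$ act properly on a locally finite building. Then $|\{g\in\Gamma: d(o,go)\leqslant t\}|\leqslant C^{t+1}$.
\end{lemma}

\begin{proof}
By finite generation, there is $q$ such that $o$ is joined to every $go$ by a gallery crossing only panels of cardinality at most $q$. A gallery can be made minimal by shortenings inside a panel and by braid moves. A braid move replaces one half of an apartment of a spherical residue of rank two by the other half. Each new panel is opposite to an old one in that residue, so it has the same cardinality. Thus our galleries can be taken minimal. There are at most $(q|S|)^t$ such galleries of length $t$ starting at $o$, and the stabiliser of $o$ is finite.
\end{proof}

\section{Combinatorial boundary}\label{s:bound}

In this section we define $\Cc(X)$ and record two consequences of compactness.

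\subsection{Construction of the compactification}

Identify $R\in\Rsph(X)$ with the point $T\mapsto\proj_T(R)$ of $\prod_{T\in\Rsph(X)}\Rsph(T)$. The closure of $\Rsph(X)$ in this product of discrete sets is the space $\Csph(X)$ of \cite{CL}.

\begin{definition}
Replace each infinite factor by its one-point compactification. We denote by $\Cc(X)$ the closure of $\Rsph(X)$ in the resulting product.
\end{definition}

This space is compact, Hausdorff and totally disconnected. Its topology is generated by the sets $\{\xi:\xi(T)=T'\}$, with $T'\in\Rsph(T)$, and their complements. Therefore a continuous action on $X$ induces a continuous action on $\Cc(X)$. By a \emph{partition} of a compact space we always mean a finite partition into clopen sets, called \emph{cells}.

Say that $R,R'\in\Rsph(X)$ are \emph{$n$-close at} a chamber $x$ if some apartment $A$ containing $x$ meets $R$ and $R'$, and each root of $A$ whose wall is within distance $n$ of $x$ meets either both residues or neither.

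\begin{lemma}\label{lem:close}
For every partition of $\Cc(X)$ there is $n$ such that residues which are $n$-close at $o$ lie in the same cell.
\end{lemma}

\begin{proof}
Suppose that $R,R'$ are $n$-close at $x$ in $A$, and let $x'$ share a panel $\sigma$ with $x$. One of the two roots of $A$ determined by $\sigma$, say $\alpha$, meets both $R$ and $R'$. The set $\alpha\cup\{x'\}$ is $W$-isometric to a subset of $\Sigma$, so it lies in an apartment $A'$ \cite[Theorem 5.73]{AB}. The isomorphism $A\to A'$ fixing $\alpha$ sends $R\cap A$ to $R\cap A'$, sends $R'\cap A$ to $R'\cap A'$, and sends $x$ into $\sigma$. So $R,R'$ are $(n-1)$-close at $x'$.

Now fix $T\in\Rsph(X)$. If $R,R'$ are $n$-close at $o$ and $n$ is large, we obtain an apartment meeting $R$, $R'$ and $T$ in which $R$ and $R'$ have the same position with respect to each wall cutting $T$. These positions determine the projection on $T$. Hence $\proj_T(R)=\proj_T(R')$. Finally, a partition depends on finitely many coordinates.
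\end{proof}

\subsection{Sectors}

For $u\in W$ and $R\in\Rsph(\Sigma)$, let $\Conv(u,R)$ be the set of spherical residues which meet every root containing $u$ and meeting $R$. If $R_k\to\xi$ in $\Csph(\Sigma)$, the \emph{sector} $Q(u,\xi)$ is $\bigcup_n\bigcap_{k\geqslant n}\Conv(u,R_k)$. By \cite[Proposition 2.30]{CL}, finitely many sectors pointing to the same $\xi$ always have a common element.

\begin{lemma}\label{lem:sector}
For each finite $F\subset W$ there is a finite subset of $\Rsph(\Sigma)$ which meets $\bigcap_{u\in F}\Conv(u,R)$ for every $R\in\Rsph(\Sigma)$.
\end{lemma}

\begin{proof}
Otherwise, enumerate $\Rsph(\Sigma)$ and choose $R_n$ for which the intersection avoids the first $n$ residues. A subsequence converges to some $\xi$, and then $\bigcap_{u\in F}Q(u,\xi)=\varnothing$.
\end{proof}

\section{Trees and cocycles}\label{s:trees}

We now attach two cocycles to each point of $\Cc(X)$, and show that each of them controls the size of galleries.

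\subsection{Construction of the cocycles}

Let $W_0$ be a torsion-free normal subgroup of finite index in $W$, and let $\mathcal L$ be the finite set of $W_0$-orbits of walls. Distinct walls in one orbit $\lambda$ do not cross. So there is a map from $W$ to the vertices of a tree $\mathcal T_\lambda$ such that the distance between the images of two chambers is the number of walls of $\lambda$ separating them; see \cite{Ja} or \cite[Section 3]{Le}.

Let $\nu(w)\in\Z^{\mathcal L}$ count the walls of each orbit separating $1$ from $w$, and put
$$E=\Z^{\mathcal L}\rtimes(W/W_0),\qquad e(w)=(\nu(w),wW_0)\in E .$$
We give $E$ the word length defined by $W/W_0$ and the standard basis of $\Z^{\mathcal L}$. Since $s\in S$ preserves its own wall, $e(s)^{-1}=(-\nu(s),sW_0)$. Hence $e(ws)=e(w)e(s)^{\pm1}$, the sign being that of $|ws|-|w|$.

Let $\xi\in\Cc(X)$. To a step $x,x'$ in a panel $\sigma$ of type $s$, attach $\epsilon$ as in Lemma \ref{lem:step}, with $\xi(\sigma)$ in place of $\proj_\sigma(R)$. For arbitrary chambers $x,x'$, define $\beta_\xi(x,x')\in W$ and $b_\xi(x,x')\in E$ by multiplying the elements $s^\epsilon$, respectively $e(s)^\epsilon$, along a gallery from $x$ to $x'$. For a fixed gallery, these products are locally constant in $\xi$. For $\xi=R\in\Rsph(X)$, Lemma \ref{lem:step} gives
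\begin{equation}\label{eq:cob}
\beta_R(x,x')=w_R(x)^{-1}w_R(x'),\qquad b_R(x,x')=e(w_R(x))^{-1}e(w_R(x')).
\end{equation}
By density, the products are independent of the gallery for every $\xi$.

If $G$ acts continuously on $X$ and $\theta\in\{\beta,b\}$, put $\theta(g,\xi)=\theta_\xi(g^{-1}o,o)$. This map is locally constant, and it is a \emph{cocycle}: $\theta(gh,\xi)=\theta(g,h\xi)\theta(h,\xi)$.

\subsection{Galleries with bounded cocycle}

The next proof uses elementary walls in the manner of \cite{OP}.

\begin{lemma}\label{lem:prefix}
There is $C_0$ such that, for every $w\in W$ and every integer $t\geqslant0$, some $v$ with $d(v,w)\leqslant C_0t$ lies in $[1,u]$ for all $u$ with $d(u,w)\leqslant t$.
\end{lemma}

\begin{proof}
Among the roots not containing a chamber $v$, only finitely many are maximal for inclusion \cite[Theorem 2.8]{BrH}. So there is $n$, independent of $v$, such that they all meet the ball $B(v,n)$.

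Apply Lemma \ref{lem:sector} to $F=B(1,n)$ and $R=\{v^{-1}\}$, and project $v^{-1}$ on the residue obtained. This gives a chamber of length at most some constant $C_0$, lying in $[u,v^{-1}]$ for all $u\in F$. Translating by $v$, we find $v^-$ with $d(v,v^-)\leqslant C_0$ and $v^-\in[1,u]$ for all $u\in B(v,n)$.

We claim that if $v\in[1,u]$ and $d(u,u')\leqslant1$, then $v^-\in[1,u']$. Otherwise, some root $\alpha$ contains $1$ and $u'$ but not $v^-$. As $v^-\in[1,v]\subset[1,u]$, it contains neither $v$ nor $u$. Its wall is thus the only wall between $u$ and $u'$. A strictly larger root therefore contains $1$ and $u$, hence also $v$. So $\alpha$ is maximal among the roots avoiding $v$, and it contains some $u''\in B(v,n)$. Then $v^-\in[1,u'']\subset\alpha$, a contradiction.

The lemma follows by applying the map $v\mapsto v^-$ to $w$, $t$ times.
\end{proof}

\begin{proposition}\label{prop:light}
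There is $C$, depending only on $(W,S)$ and $W_0$, with the following property. If $\theta\in\{\beta,b\}$, $\xi\in\Cc(X)$, and $x_0,\dots,x_m$ is a gallery with $|\theta_\xi(x_0,x_i)|\leqslant t$ for all $i$, then $d(x_0,x_m)\leqslant C(t+1)$.
\end{proposition}

\begin{proof}
By density we may assume that $\xi$ is a spherical residue $R$, of type $J$ say. Put $w_i=w_R(x_i)$. Consecutive $w_i$ are equal or adjacent.

Suppose first that $\theta=b$. By \eqref{eq:cob}, the images of the $w_i$ in $\mathcal T_\lambda$ form a path whose distance to the image of $1$ stays in $[n-t,n+t]$, where $n=\nu(w_0)_\lambda$. All its vertices have the same ancestor at level $\max(n-t,0)$, so they lie within $3t$ of the first one. Summing over $\lambda$ gives $d(w_0,w_i)\leqslant3|\mathcal L|t$. We are reduced to $\theta=\beta$.

Choose $c\in R$. The elements $\delta(c,x_i)\in W_Jw_i$ form a connected subset of a union of $|W_J|$ balls of radius $t$. This subset has diameter at most $|W_J|(2t+1)$. We are reduced to $R=\{c\}$.

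Let $v$ be given by Lemma \ref{lem:prefix} for $w_0$ and $t+1$. When $v\in[1,\delta(c,x)]$, there is a unique chamber $a(x)$ on a minimal gallery from $c$ to $x$ with $\delta(c,a(x))=v$. Let $z$ be the projection of $c$ on the panel of $x_i$ and $x_{i+1}$. Then $\delta(c,z)$ is within $t+1$ of $w_0$, and $z$ lies on minimal galleries from $c$ to both chambers. Hence $a(x_i)=a(z)=a(x_{i+1})$. It follows that
$$d(x_0,x_m)\leqslant d(w_0,v)+d(v,w_m)\leqslant2C_0(t+1)+t.\qedhere$$
\end{proof}

Let $\theta$ be a cocycle for an action of $G$ on $Y$, with values in a group with a word length. A \emph{$K$-chain}, for $K\subset G$, is a sequence $1=g_0,g_1,\dots,g_m$ with $g_{i+1}\in Kg_i$. We write $G_\theta(K,t)$ for the set of ends $g_m$ of those $K$-chains for which some $y\in Y$ satisfies $|\theta(g_i,y)|\leqslant t$ for all $i$.

\begin{corollary}\label{cor:light}
Let $G$ act continuously on $X$, let $K\subset G$ be compact and let $\theta\in\{\beta,b\}$. Then $d(o,go)\leqslant C(t+1)$ for all $g\in G_\theta(K,t)$, where $C$ depends on $K$.
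\end{corollary}

\begin{proof}
The set $K^{-1}o$ is finite, so consecutive chambers $g_i^{-1}o$ are at bounded distance. Join them by minimal galleries and apply Proposition \ref{prop:light}.
\end{proof}

\section{Amenability}\label{s:amen}

We first recall how amenability is inherited from stabilisers, and then introduce the dimension of an action. Measures carry the total variation norm.

\subsection{Amenable actions}

An action of a locally compact group $G$ on a compact space $Y$ is \emph{amenable} \cite{AR} if, for all compact $K\subset G$ and $\eps>0$, some weak-$*$ continuous map $m:Y\to\PR(G)$ is \emph{$(K,\eps)$-equivariant}: $\Vert m(gy)-gm(y)\Vert\leqslant\eps$ for $g\in K$ and $y\in Y$. The following is a variant of \cite[Proposition 11]{Oz}.

\begin{proposition}\label{prop:induce}
Let $G$ act on compact spaces $Y'$ and $Y$, and on a set $\mathcal D$ with open stabilisers which act amenably on $Y$. Suppose that for all $K,\eps$ there is a locally constant $(K,\eps)$-equivariant map $\zeta$ from $Y'$ to the finitely supported probability measures on $\mathcal D$. Then $G$ acts amenably on $Y'\times Y$.
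\end{proposition}

\begin{proof}
Write each $a\in\mathcal D$ as $t_a\bar a$, where $t_a\in G$ and $\bar a$ is a fixed representative of its orbit. The measures $\zeta(y')$ are supported in one finite set $\mathcal D_0$. The elements $t_{ga}^{-1}gt_a\in G_{\bar a}$, for $g\in K$ and $a\in\mathcal D_0$, range over compact sets. Choose maps $\eta_{\bar a}:Y\to\PR(G_{\bar a})$ which are equivariant up to $\eps$ on these sets, and put $\eta^a(y)=t_a\eta_{\bar a}(t_a^{-1}y)$. Then $\Vert\eta^{ga}(gy)-g\eta^a(y)\Vert\leqslant\eps$ for $g\in K$ and $a\in\mathcal D_0$. Hence $m(y',y)=\sum_a\zeta(y')(a)\,\eta^a(y)$ is $(K,2\eps)$-equivariant.
\end{proof}

\subsection{The dimension of an action}

Until the end of Section \ref{s:light}, a discrete group $\Gamma$ acts on a compact Hausdorff totally disconnected space $Y$. The letters $K$ and $L$ denote finite subsets of $\Gamma$ containing $1$, and $K$ is symmetric. A \emph{$K$-edge} of $Z\subset Y$ is a pair $(k,y)$ with $k\in K$ and $y,ky\in Z$.

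\begin{definition}\label{def:dim}
A closed set $Z\subset Y$ is \emph{$(K,L)$-colourable with $n$ colours} if, for every partition $\cP$ of $Y$, there are locally constant maps $\chi:Z\to\{1,\dots,n\}$ and $u:Z\to L$ such that $u(y)y$ and $u(ky)ky$ lie in the same cell of $\cP$ for every $K$-edge with $\chi(y)=\chi(ky)$.

We let $\dim(\Gamma,Z)$ be the least $N$ such that, for every $K$, there is $L$ for which $Z$ is $(K,L)$-colourable with $N+1$ colours.
\end{definition}

Note that $L$ does not depend on $\cP$. Thus each monochromatic component is arbitrarily close to a piece of orbit of bounded size.

\begin{proposition}\label{prop:lower}
If some $y\in Y$ has finite stabiliser, then $\asdim\Gamma\leqslant\dim(\Gamma,Y)$.
\end{proposition}

\begin{proof}
Let $Y$ be $(K,L)$-colourable with $N+1$ colours. For a finite $F\subset\Gamma$, use a partition separating the points of $LFy$, and give $g\in F$ the colour $\chi(gy)$. The point $u(gy)gy$ is constant on each monochromatic component of $F$ for the edges $\{g,kg\}$. So these components have at most $|L||\Gamma_y|$ elements. By compactness, $\Gamma$ has a colouring with the same bound. As $K$ is arbitrary, the inequality follows.
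\end{proof}

\begin{lemma}\label{lem:shadow}
Let $Z$ be $(K,L)$-colourable with $n$ colours, and let $\cP$ be a partition. There are locally constant maps $\chi:Z\to\{1,\dots,n\}$, $u:Z\to L$ and $\phi:Z\to Z$ such that $\phi(y)$ lies in the cell of $y$ and, on every monochromatic $K$-edge,
$$\phi(ky)=k\phi(y),\qquad u(ky)\phi(ky)=u(y)\phi(y).$$
\end{lemma}

\begin{proof}
Each $z\in Y$ has a clopen neighbourhood $O_z$ with two properties. First, an element $g\in LKL^{-1}$ with $gO_z\cap O_z\neq\varnothing$ fixes $z$. Second, for $g\in L^{-1}$, the set $gO_z$ lies in one cell of $\cP$, and misses $Z$ unless $gz\in Z$. Take a partition each cell $U$ of which lies in some $O_{z_U}$, and let $\chi,u$ be associated with it. Put $\phi(y)=u(y)^{-1}z_U$, where $U$ contains $u(y)y$. Along a monochromatic edge, $U$ does not change and $u(ky)ku(y)^{-1}$ fixes $z_U$.
\end{proof}

\begin{proposition}\label{prop:maps}
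Suppose that $\dim(\Gamma,Y)\leqslant N$. For all $K$ and $\eps$ there is a locally constant $(K,\eps)$-equivariant map $\mu:Y\to\PR(Y)$ whose values are supported on at most $N+1$ points.
\end{proposition}

\begin{proof}
Fix $r\geqslant1$ and apply Lemma \ref{lem:shadow} to $Y$ and $K^{2r+1}$. For each colour $i$, let $d_i(y)\in\mathbb N\cup\{\infty\}$ be the least $j$ such that $K^jy$ contains a point of colour $i$. Put $m_i(y)=\max(0,r-d_i(y))$. If $m_i(y)>0$, put $\phi_i(y)=g^{-1}\phi(gy)$, where $g\in K^r$ and $\chi(gy)=i$. This is independent of $g$, and $\phi_i(ky)=k\phi_i(y)$ for $k\in K$ whenever both sides are defined. Moreover $|m_i(ky)-m_i(y)|\leqslant1$.

Place mass $m_i(y)$ at $\phi_i(y)$ for each $i$. The total mass is at least $r$, so normalising gives a $(K,2(N+1)/r)$-equivariant map.
\end{proof}

The last lemma of this section plays the role of the union theorem for asymptotic dimension.

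\begin{lemma}\label{lem:glue}
Let $Z'\subset Z$ be closed, and fix a number of colours. Suppose that every closed subset of $Y$ contained in $Z\setminus Z'$ is $(K,L)$-colourable, and that $Z'$ is $(KL^{-1}LK,L')$-colourable. Then $Z$ is $(K,L'KL^{-1}L)$-colourable.
\end{lemma}

\begin{proof}
Given $\cP$, choose $\chi',u'$ on $Z'$ and extend them to locally constant maps on $Y$. The pairs $(y,ky)$ with $k\in KL^{-1}LK$ which violate the condition of Definition \ref{def:dim} form a compact set disjoint from $Z'\times Z'$. So the condition holds on a clopen set $V\supset Z'$.

Choose a partition $\cP'$ refining $\cP$ such that, for each cell $U$ and each $g\in KL^{-1}$, the following data are constant for $z\in gU$: membership in $V$, the values $\chi'(z)$ and $u'(z)$, and the $\cP$-cell of $u'(z)z$. Consider a cell $U$ and a colour $i$. If some $g\in KL^{-1}$ satisfies $gU\subset V$ and $\chi'(gU)=i$, choose one and put $v(U,i)=u'(gU)g$. Otherwise put $v(U,i)=1$. In both cases $v(U,i)U$ lies in one cell of $\cP$.

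Choose $\chi,u$ on $Z\setminus V$ for the partition $\cP'$. On $Z\cap V$ we use $\chi'$ and $u'$. On $Z\setminus V$ we use $\chi$ and $y\mapsto v(U,\chi(y))u(y)$, where $U$ contains $u(y)y$.

The required condition is clear for edges inside either part. Let $(k,y)$ be an edge of colour $i$ with $y\notin V$ and $ky\in V$. The element $ku(y)^{-1}$ shows that some $g$ was chosen for $(U,i)$. The points $gu(y)y$ and $ky$ lie in $V$, have colour $i$, and differ by $gu(y)k^{-1}\in KL^{-1}LK$. So $u'$ moves them into the same cell of $\cP$, as required. The remaining case is symmetric.
\end{proof}

In particular, a finite union of closed sets of dimension at most $N$ has dimension at most $N$.

\section{Amenability for light cocycles}\label{s:light}

Call a locally constant cocycle $\theta$ on $\Gamma\times Y$ \emph{light} if for every $K$ there is $C$ such that $|\Gamma_\theta(K,t)|\leqslant C^{t+1}$ for all $t$. In this section $E$ is any finitely generated virtually abelian group, $N=\asdim W$, and we prove the following.

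\begin{theorem}\label{thm:light}
If there are light cocycles $\beta:\Gamma\times Y\to W$ and $b:\Gamma\times Y\to E$, then all point stabilisers belong to $\cF$, and $\dim(\Gamma,Y)\leqslant N$.
\end{theorem}

\subsection{Stabilisers}

Put $\gamma=(\beta,b)$. On a stabiliser $\Gamma_y$, the map $b(\cdot,y)$ is a homomorphism. A subset $K$ of its kernel generates a subgroup contained in the finite set $\Gamma_b(K,0)$. Hence $\Gamma_y\in\cF$. The image $\gamma(\Gamma_y,y)$ belongs to $\cF$ and is virtually torsion-free, so it is virtually abelian.

The group $W$ acts properly and cocompactly on a CAT(0) space. Its virtually abelian subgroups therefore satisfy the ascending chain condition \cite[II.7.5]{BH}, and so do those of $W\times E$.

\begin{lemma}\label{lem:norm}
Let $A<W$ be virtually abelian, with normaliser $\mathrm N(A)$. Every finitely generated subgroup of $\mathrm N(A)/A$ has asymptotic dimension at most $N$.
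\end{lemma}

\begin{proof}
Write the subgroup as $H/A$. Then $H$ is finitely generated, and normalises a characteristic free abelian subgroup $A_0$ of finite index in $A$. By the flat torus theorem \cite[II.7.1(5)]{BH}, it has a subgroup $A_0\times H'$ of finite index. The map $H'\to H/A$ has finite kernel and image of finite index, and $H'<W$.
\end{proof}

Say that a nonempty closed set $Z$ has \emph{type} $D<W\times E$ if there is a finite symmetric set $I\subset\Gamma$ fixing $Z$ pointwise, such that the functions $\gamma(h,\cdot)$, $h\in I$, are constant on $Z$ and their values generate $D$. Then $D$ is virtually abelian. The space $Y$ has trivial type.

Suppose that the theorem fails. We can then choose $D$ maximal among the types of closed sets of dimension greater than $N$. We fix such a set $Z$, together with $I$. For finite $P\subset\Gamma$, put
$$Z_P=\{y\in Z:\ gy=y\text{ and }\gamma(g,y)\notin D\text{ for some }g\in P\}.$$
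This is a finite union of closed sets of strictly larger types. Therefore
\begin{equation}\label{eq:ZP}
\dim(\Gamma,Z_P)\leqslant N .
\end{equation}

\begin{lemma}\label{lem:conj}
If $y,gy\in Z\setminus Z_P$ and $P\supset g^{-1}Ig\cup gIg^{-1}$, then $\gamma(g,y)$ normalises $D$.
\end{lemma}

\begin{proof}
For $h\in I$, the element $g^{-1}hg\in P$ fixes $y$. So $\gamma(g,y)^{-1}\gamma(h,gy)\gamma(g,y)\in D$. Exchanging $y$ and $gy$ gives the opposite inclusion.
\end{proof}

\subsection{Potentials}

For $\theta\in\{\beta,b\}$, let $D_\theta$ be the projection of $D$ to the target of $\theta$, and let $Q_\theta=\mathrm N(D_\theta)/D_\theta$. Choose a shortest lift $\tilde q$ of each $q\in Q_\theta$. The group $Q_b$ is finitely generated and virtually abelian. We fix a left-invariant word metric on it, and write $B_t$ for the ball of radius $t$ around $1$.

\begin{definition}
A \emph{$(K,\theta)$-potential} on a closed set $Z'\subset Z$ is a locally constant map $f:Z'\to Q_\theta$ such that, for every $K$-edge of $Z'$, the element $\theta(k,y)$ normalises $D_\theta$ and $f(ky)=\theta(k,y)f(y)$.
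\end{definition}

Fix $K$ and $\theta$. Let $Y_r$ be the product of $Y$ with the ball of radius $r$ in the target of $\theta$. Let $\sim_r$ be the equivalence relation on $Y_r$ generated by those moves
$$(y,a)\longmapsto(ky,\theta(k,y)a),\qquad k\in K\cup I,$$
which stay in $Y_r$. Every point equivalent to $(y,a)$ has the form $(gy,\theta(g,y)a)$, with $g$ in the finite set
$$L_r=\Gamma_\theta(K\cup I,2r).$$
So equivalent points are joined by at most $|L_r|$ moves, and $\sim_r$ is a finite union of graphs of homeomorphisms between clopen sets. In particular it is closed, and the saturation of a clopen set is clopen.

\begin{lemma}\label{lem:lift}
For each finite $F\subset Q_\theta$ there is $r\geqslant\max_{q\in F}|\tilde q|$ with the following property. If $(k,y)$ is a $K$-edge of $Z$, if $\theta(k,y)$ normalises $D_\theta$, and if $q$ and $q'=\theta(k,y)q$ lie in $F$, then $(y,\tilde q)\sim_r(ky,\tilde q')$. For $\theta=b$ and $F=B_t$, one can take $r\leqslant C(t+1)$.
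\end{lemma}

\begin{proof}
First move to $(ky,\theta(k,y)\tilde q)$. The element $\tilde q'(\theta(k,y)\tilde q)^{-1}$ ranges over a finite subset of $D_\theta$. Write it as a shortest word in the values of $\theta$ on $I$, and perform the corresponding moves. They fix $ky$. For $\theta=b$ and $F=B_t$, the lifts have length $O(t+1)$. So does the word, because subgroups of $E$ are undistorted.
\end{proof}

The next two lemmas pass from potentials to colourings and back.

\begin{lemma}\label{lem:A}
For all $K$ and finite $F\subset Q_\theta$ there is $L$ such that every closed $Z'\subset Z$ having a $(K,\theta)$-potential with values in $F$ is $(K,L)$-colourable with one colour.
\end{lemma}

\begin{proof}
Take $r$ from Lemma \ref{lem:lift} and $L=L_r$. If $f$ is the potential, the class of $(y,\widetilde{f(y)})$ does not change along $K$-edges of $Z'$. Order $L$ and the cells of the given partition. Let $U(y)$ be the first cell met by the projection of this class to $Y$, and let $u(y)$ be the first element of $L$ sending $y$ into $U(y)$. Both are locally constant in $y$.
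\end{proof}

\begin{lemma}\label{lem:B}
For all $K$ and $L$ there is $P$ such that every closed $Z'\subset Z\setminus Z_P$ which is $(K,L)$-colourable with one colour has a $(K,\beta)$-potential.
\end{lemma}

\begin{proof}
Put $\Lambda=K\cup L^{-1}L$ and $P=\Lambda(K\cup I)\Lambda$. Apply Lemma \ref{lem:shadow} to $Z'$, with a partition on whose cells all $\beta(k,\cdot)$, $k\in K$, are constant. For each of the finitely many points $z=u(y)\phi(y)$, choose $v(z)\in L$ with $v(z)^{-1}z\in Z'$. Put $g(y)=v(z)^{-1}u(y)$.

The point $g(y)\phi(y)$ lies in $Z'$ and does not change along $K$-edges. By Lemma \ref{lem:conj}, we may define $f(y)\in Q_\beta$ as the class of $\beta(g(y),\phi(y))^{-1}$. For an edge $(k,y)$, the element $g(ky)kg(y)^{-1}\in P$ fixes $g(y)\phi(y)$, so the value of $\beta$ on it lies in $D_\beta$. This reads $f(ky)=\beta(k,\phi(y))f(y)$. Finally $\beta(k,\phi(y))=\beta(k,y)$.
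\end{proof}

\subsection{Markers}

Since $Q_b$ is virtually abelian, there is $M$ such that, for every integer $\rho\geqslant1$, a subset of $B_{3\rho}$ with mutual distances greater than $\rho$ has at most $M$ elements. What matters below is that $M$ does not depend on $K$.

\begin{lemma}\label{lem:rule}
Fix $\rho$ and $C$. For $t$ large enough and $n\leqslant C^{t+1}$, one can assign to every injection $\iota:B_t\to\{1,\dots,n\}$ a colour $\chi(\iota)\in\{1,\dots,M\}$ and a point $p(\iota)\in B_\rho$ with the following property. Suppose that $a\in B_\rho$, that $\iota'(aq)=\iota(q)$ whenever $q,aq\in B_t$, and that $\chi(\iota')=\chi(\iota)$. Then $p(\iota')=ap(\iota)$.
\end{lemma}

\begin{proof}
Call a labelling \emph{proper} if distinct points within distance $3\rho$ have distinct labels. Following \cite{CV,GPS}, we relabel a point $q$ by the following list, indexed by $c\in B_{3\rho}\setminus\{1\}$: the first position at which the binary expansions of the labels of $q$ and $qc$ differ, together with the digit of $q$ at that position. The new labelling is proper. Indeed, the entry of index $c$ in the list of $q$ records a digit which $qc$ does not have, so it cannot occur in the list of $qc$. The number of labels drops from $n$ to at most $(2\lceil\log_2 n\rceil+2)^{|B_{3\rho}|}$. After two such rounds, it is some $n'=o(t)$.

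Now go through the $n'$ labels in order. Mark a point if no point within distance $\rho$ is already marked. When marking it, give it the least colour not used by the marked points within distance $3\rho$. Points with equal labels do not interfere, and $M$ colours suffice. In the end every point is within $\rho$ of a marked point.

This procedure commutes with left translations, and its outcome at $q$ depends only on the initial labels on $qB_{3\rho(n'+2)}$. Take $t\geqslant3\rho(n'+2)+2\rho$, so that $\iota$ determines the outcome on $B_{2\rho}$. Let $p(\iota)$ be a marked point of $B_\rho$, and let $\chi(\iota)$ be its colour. In the situation of the statement, $p(\iota)$ and $a^{-1}p(\iota')$ are marked for $\iota$, have the same colour, and are within distance $3\rho$. So they are equal.
\end{proof}

\begin{lemma}\label{lem:markers}
For every $K$ there are $\rho$ and $P$ such that every closed $Z'\subset Z\setminus Z_P$ is a union of $M$ closed sets, each having a $(K,b)$-potential with values in $B_\rho$.
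\end{lemma}

\begin{proof}
Choose $\rho$ such that $B_\rho$ contains the classes of all the elements $b(k,y)$, $k\in K$, which normalise $D_b$. For each $t$, let $r\leqslant C(t+1)$ be given by Lemma \ref{lem:lift} for $B_t$. Since $b$ is light, $n=|L_r||B_t|$ is at most exponential in $t$. Fix $t$ for which Lemma \ref{lem:rule} applies to $n$, and put $P=L_r\cup KIK$.

For $y\in Z'$, the points $(y,\tilde q)$ with $q\in B_t$ are pairwise inequivalent. Indeed, an equivalence would give $g\in L_r$ fixing $y$ with $b(g,y)=\tilde q'\tilde q^{-1}\notin D_b$. As $\sim_r$ is closed, the same holds for all $y$ in a clopen set $V\supset Z'$.

Say that two classes \emph{conflict} if they contain $(y,\tilde q)$ and $(y,\tilde q')$, for some $y\in V$ and distinct $q,q'\in B_t$. A class conflicts with fewer than $n$ classes, and not with itself. As a relation on $Y_r$, conflict is again a finite union of graphs of homeomorphisms between clopen sets. So $Y_r$ is covered by finitely many clopen sets without internal conflict. We may saturate these sets and make them disjoint. Treat them in order, giving each class the least label not yet carried by a class in conflict with it. This yields a locally constant labelling $Y_r\to\{1,\dots,n\}$, constant on classes, which separates conflicting classes.

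For $y\in Z'$, let $\iota_y(q)$ be the label of $(y,\tilde q)$. The map $\iota_y$ is injective on $B_t$, and locally constant in $y$. Let $(k,y)$ be a $K$-edge of $Z'$. By Lemma \ref{lem:conj}, $b(k,y)$ has a class $a\in B_\rho$. By Lemma \ref{lem:lift}, $\iota_{ky}(aq)=\iota_y(q)$ whenever $q,aq\in B_t$. Hence $y\mapsto p(\iota_y)$ is a potential on each level set of $y\mapsto\chi(\iota_y)$.
\end{proof}

\subsection{The optimal number of colours}

\begin{lemma}\label{lem:sharp}
For every $K$ there is $L(K)$ such that every closed $Z'\subset Z$ having a $(K,\beta)$-potential is $(K,L(K))$-colourable with $N+1$ colours.
\end{lemma}

\begin{proof}
Let $F_1\subset Q_\beta$ be the finite set of classes of those $\beta(k,y)$, $k\in K$, which normalise $D_\beta$. Join $q$ to $aq$ for all $a\in F_1$. By Lemma \ref{lem:norm}, applied in each coset of $\langle F_1\rangle$, there are a colouring of $Q_\beta$ with $N+1$ colours and a finite set $F_2$ such that $q'q^{-1}\in F_2$ whenever $q,q'$ lie in one monochromatic component. Choose a base point in each component, and write $q^\circ$ for the base point of the component of $q$.

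Given a potential $f$, give $y$ the colour of $f(y)$. On each colour class, $y\mapsto f(y)(f(y)^\circ)^{-1}$ is a potential with values in $F_2$. Now apply Lemma \ref{lem:A}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:light}]
Fix $K$. Put $K_1=K$ and $\Lambda_1=L(K)$, and for $1\leqslant i<M$ put
$$K_{i+1}=K\Lambda_i^{-1}\Lambda_iK,\qquad\Lambda_{i+1}=L(K_{i+1})K\Lambda_i^{-1}\Lambda_i .$$
The sets $K_i$ increase. Apply Lemmas \ref{lem:markers}, \ref{lem:A} and \ref{lem:B}, in this order, to $K_M$. We obtain $P$ such that every closed $Z'\subset Z\setminus Z_P$ is a union of closed sets $Z'_1,\dots,Z'_M$ with $(K_M,\beta)$-potentials.

From now on all colourings have $N+1$ colours. By Lemma \ref{lem:sharp}, $Z'_i$ is $(K_i,L(K_i))$-colourable. By Lemma \ref{lem:glue} and induction, $Z'_1\cup\dots\cup Z'_i$ is $(K,\Lambda_i)$-colourable. So $Z'$ is $(K,\Lambda_M)$-colourable, and $\Lambda_M$ does not depend on $Z'$. Using \eqref{eq:ZP} and Lemma \ref{lem:glue} once more, we find that $Z$ is $(K,L)$-colourable for some $L$. Hence $\dim(\Gamma,Z)\leqslant N$, contrary to the choice of $Z$.
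\end{proof}

\section{Amenability for buildings}\label{s:main}

We return to the cocycles of Section \ref{s:trees} and prove the two theorems.

\subsection{Proper actions}

\begin{proof}[Proof of Theorem A]
Corollary \ref{cor:light}, together with Lemma \ref{lem:growth} for the subgroups $\langle K\rangle$, shows that $\beta$ and $b$ are light. Theorem \ref{thm:light} gives the upper bound, and shows that the stabilisers of points of $\Csph(X)$ lie in $\cF$. By Proposition \ref{prop:maps}, the action is $N$-$\cF$-amenable.

The lower bound is Proposition \ref{prop:lower}, applied to a chamber. If the action is cocompact, then $\Gamma$ is quasi-isometric to $X$, which contains $W$ isometrically. So $\asdim\Gamma\geqslant N$ in that case.
\end{proof}

\begin{example}\label{ex:proper}
Let $\Gamma$ be a free abelian subgroup of countably infinite rank in the additive group $\Z_p$. It acts by unipotent matrices on the tree of $\mathrm{SL}_2(\mathbb Q_p)$, with abelian stabilisers. It has a free orbit in the boundary $\mathbb Q_p\cup\{\infty\}$. By Proposition \ref{prop:lower}, the action on the compactification has infinite dimension.
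\end{example}

\subsection{Arbitrary actions}

The Davis realisation $|X|$ is the geometric realisation of the poset $\Rsph(X)$. It is a complete CAT(0) complex with finitely many shapes of simplices \cite[Chapter 18]{Da}. Barycentric coordinates therefore define an equivariant Lipschitz map $\kappa:|X|\to\PR(\Rsph(X))$.

A nonempty finite set $A\subset|X|$ has a circumcentre $c(A)$ and a circumradius $r(A)$. The CAT(0) inequality gives $\max_{a\in A}d(z,a)^2\geqslant r(A)^2+d(z,c(A))^2$ for all $z$. Hence
\begin{equation}\label{eq:centre}
d(c(A),c(A'))^2\leqslant r(A')^2-r(A)^2\qquad\text{whenever }A\subset A'.
\end{equation}

\begin{proof}[Proof of Theorem B]
Amenability passes to closed subgroups and closed invariant subsets \cite{AR}. Applying this to $G_R$ and $\{R\}\times Y$ proves one implication. For the other, we construct the maps $\zeta$ of Proposition \ref{prop:induce}, with $Y'=\Cc(X)$ and $\mathcal D=\Rsph(X)$.

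\medskip
{\bf Construction of $\zeta$.} Let $K\subset G$ be compact and symmetric, with $1\in K$. The set $b(K\times\Cc(X))$ is finite. Choose a nonempty finite $F\subset E$ with $|aF\triangle F|\leqslant\eps|F|$ for all $a$ in this set.

For $q\in F$, let $A_m(\xi,q)$ be the set of chambers $g_j^{-1}o$, where $g_0,\dots,g_j$ runs over the $K$-chains with $j\leqslant m$ and $b(g_i,\xi)q\in F$ for all $i$. This set depends only on the restriction of $b_\xi(\cdot,o)$ to the finite set $K^mo$. So it is finite and locally constant in $\xi$. By Corollary \ref{cor:light}, its circumradius is at most some $r_\infty$ independent of $m$, $\xi$ and $q$. Put
$$\zeta(\xi)=\frac1{n|F|}\sum_{q\in F}\sum_{m=1}^n\kappa\bigl(c(A_m(\xi,q))\bigr).$$

{\bf Almost equivariance.} Let $k\in K$, and suppose that $q$ and $q'=b(k,\xi)q$ lie in $F$. Adding a first step $k$ or $k^{-1}$ to a chain shows that
$$A_{m-1}(\xi,q)\subset k^{-1}A_m(k\xi,q')\subset A_{m+1}(\xi,q).$$
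The set $A_m(\xi,q)$ lies between the same two sets. Write $r_m=r(A_m(\xi,q))$. By \eqref{eq:centre}, the circumcentres of $A_m(\xi,q)$ and $k^{-1}A_m(k\xi,q')$ are at distance at most $2(r_{m+1}^2-r_{m-1}^2)^{1/2}$. By the Cauchy--Schwarz inequality, the mean of these numbers over $1\leqslant m\leqslant n$ is at most $2r_\infty\sqrt{2/n}$. The unmatched elements of $F$ contribute at most $\eps$. Therefore
$$\Vert\zeta(k\xi)-k\zeta(\xi)\Vert\leqslant\eps+2\,\mathrm{Lip}(\kappa)\,r_\infty\sqrt{2/n},$$
which is at most $2\eps$ for large $n$.
\end{proof}

\begin{corollary}
A discrete group $G$ acting on a building is exact if and only if the stabilisers of spherical residues are exact.
\end{corollary}

\begin{proof}
A discrete group is exact if and only if it acts amenably on some compact space, and then it acts amenably on its Stone--\v Cech compactification \cite[Theorem 5.1.7]{BO}. Let $Y$ be the Stone--\v Cech compactification of $G$. For each subgroup $H$, it maps $H$-equivariantly to that of $H$. So exact subgroups act amenably on $Y$, and Theorem B applies. Conversely, exactness passes to subgroups.
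\end{proof}

\section{The Farrell--Jones conjecture}\label{s:FJ}

In this section $X$ is locally finite and $\Gamma$ is a discrete group acting properly on it; in particular $\Gamma$ is countable. The conjecture is always meant in $K$- and $L$-theory, with coefficients in additive categories. Since $\Csph(X)$ is totally disconnected, we have to transfer Theorem A to contractible spaces.

\subsection{Homotopy actions}

Suppose that $\Gamma$ acts on a space $\mathcal X$, and that $(H_t)_{t\in[0,1]}$ is a homotopy of $\mathcal X$ with $H_1=\mathrm{id}$ and $H_sH_t=H_{st}$. Then $H_0$ is a retraction onto a subspace $B$. As in \cite{We}, the formula
\begin{equation}\label{eq:hact}
\Theta(g_k,t_k,\dots,t_1,g_0,y)=H_0\,g_k\,H_{t_k}\cdots g_1\,H_{t_1}\,g_0\,y
\end{equation}
defines a homotopy coherent action on $B$. We use the following criterion of Bartels--L\"uck and Wegner \cite{BL,We}, in the form given in \cite[Section 2]{Ba}. It applies to $\cF$, which is closed under conjugation, subgroups and overgroups of finite index.

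\begin{theorem}\label{thm:crit}
Let $\Theta_n$ be homotopy coherent actions of $\Gamma$ on compact contractible polyhedra $B_n$ of bounded dimension. Let $f_n$ be continuous maps from $B_n$ to the probability measures with at most $N'$ atoms on a $\Gamma$-set with stabilisers in $\cF$, where $N'$ is fixed. Suppose that, for all $k$ and $g_0,\dots,g_k$,
$$\sup_{y,t_1,\dots,t_k}\Vert f_n(\Theta_n(g_k,t_k,\dots,t_1,g_0,y))-g_k\cdots g_0f_n(y)\Vert\longrightarrow0 .$$
Then $\Gamma$ satisfies the Farrell--Jones conjecture relative to $\cF$.
\end{theorem}

\subsection{A flow on the Tits cone}

Let $\mathsf C$ be the set of $a\in\R_{\geqslant0}^S$ such that $J(a)=\{s:a_s=0\}$ is spherical. The interior of the Tits cone is $\Omega=W\mathsf C$. It is convex, $\mathsf C$ is a strict fundamental domain, and the walls are locally finite in $\Omega$ \cite[Appendix D]{Da}. We now view roots as linear forms. The residue $\{w:z\in w\mathsf C\}$ of a point $z$ meets the root $\alpha$ exactly when $\alpha(z)\geqslant0$. Put
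$$\Hull(z)=\{z'\in\Omega:\alpha(z')\geqslant0\text{ for every positive root $\alpha$ with }\alpha(z)\geqslant0\}.$$

Let $\mathcal X$ be the quotient of $X\times\mathsf C$ which identifies $(x,a)$ with $(x',a)$ when $\delta(x,x')\in W_{J(a)}$. For $y=[x,a]$, we call the $a_s$ the \emph{coordinates} of $y$, and we put $\pi(y)=\delta(o,x)a\in\Omega$. For $u\geqslant0$, let $R_u(y)$ be the residue of $x$ of type $\{s:a_s\leqslant u\}$.

Let $z\in\Hull(\pi(y))$. In an apartment containing $o$ and $y$ there is a unique point over $z$, which we denote by $y|z$. It does not depend on the apartment. Indeed, the shortest $w'$ with $z\in w'\mathsf C$ lies in $[1,w]$, where $w$ is the shortest element with $\pi(y)\in w\mathsf C$. So $y|z$ lies in a chamber between $o$ and $\proj_{R_0(y)}(o)$. The map $(y,z)\mapsto y|z$ is continuous, since it is continuous when $y$ ranges over one chamber.

\begin{proposition}\label{prop:flow}
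For every partition $\cP$ of $\Csph(X)$ there is a homotopy $H_t$ of $\mathcal X$ with $H_1=\mathrm{id}$ and $H_sH_t=H_{st}$ such that:
\begin{enumerate}[(i)]
\item $B=H_0(\mathcal X)$ is a compact contractible polyhedron of dimension $|S|$;
\item $R_0(H_ty)$ and $R_0(y)$ always lie in the same cell of $\cP$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $n$ be given by Lemma \ref{lem:close}, and let $\Psi$ be the finite set of positive roots whose walls are within distance $n$ of $1$.

\medskip
{\bf The vector field.} For $z\in\Omega$, the reflections in the roots of $\Psi$ vanishing at $z$ generate a finite group $W'$ which fixes $z$. Only finitely many groups $W'$ occur. Apply Lemma \ref{lem:sector} to $F=W'$ and to the residue of $z$. It provides a point $p$, in a fixed finite subset of $\Omega$, such that $w^{-1}p\in\Hull(z)$ for all $w\in W'$. The mean $r_z$ of these points lies in $\Hull(z)$ and is fixed by $W'$. The points $r_z$ form a finite set; let $\Delta_0$ be its convex hull.

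For $z'$ near $z$, a root which does not vanish at $z$ has the same sign at $z'$. Hence $r_z\in\Hull(z')$, and the roots of $\Psi$ vanishing at $z'$ vanish at $r_z$. A partition of unity now gives a smooth map $r:\Omega\to\Delta_0$ such that $r(z)\in\Hull(z)$, and $\alpha(r(z))=0$ whenever $\alpha\in\Psi$ and $\alpha(z)=0$.

\medskip
{\bf The flow.} Consider the equation $\dot z=r(z)-z$. A forward trajectory stays in the convex hull of $\Delta_0\cup\{z(0)\}$, so it is defined for all $t\geqslant0$. The field is tangent to the walls of $\Psi$. Thus the sign ($+$, $0$ or $-$) of each $\alpha\in\Psi$ is constant along trajectories. If $\alpha$ is any positive root, then $\alpha(\dot z)\geqslant-\alpha(z)$ wherever $\alpha(z)\geqslant0$. So $\{\alpha>0\}$ is forward invariant, and so is its closure. This means that $z(t)\in\Hull(z(0))$.

Choose a compact convex polytope $\Delta\subset\Omega$ whose interior contains $\Delta_0$ and a point $z_0$ of the open orthant. Write $\Delta=\{\ell_j\leqslant0\text{ for all }j\}$, with $\ell_j$ affine and $\ell_j\leqslant-1$ on $\Delta_0$. Along trajectories, $\dot\ell_j\leqslant-1-\ell_j$. Therefore $\Delta$ is forward invariant, and the time $\tau(z)$ of first entry into $\Delta$ is finite and continuous.

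\medskip
{\bf The homotopy.} Put $H_t(y)=y\,|\,z\bigl((1-t)\tau(\pi(y))\bigr)$, where $z(\cdot)$ is the trajectory of $\pi(y)$. Since $\tau(\pi(H_ty))=t\,\tau(\pi(y))$, we have $H_sH_t=H_{st}$. The image of $H_0$ is $B=\pi^{-1}(\Delta)$. It is a finite union of polytopes of dimension at most $|S|$, glued along faces, and it contracts by $y\mapsto y|((1-t)\pi(y)+tz_0)$. Finally, $R_0(y)$ and $R_0(H_ty)$ are $n$-close at $o$, which proves (ii).
\end{proof}

\subsection{Conclusion}

\begin{corollary}
A discrete group acting properly on a locally finite building satisfies the Farrell--Jones conjecture.
\end{corollary}

\begin{proof}
Exhaust $\Gamma$ by increasing finite sets $K_n$, and fix $n$. By Theorem A and Proposition \ref{prop:maps}, there is a locally constant $(K_n,n^{-2})$-equivariant map $\mu$ from $\Csph(X)$ to the probability measures supported on at most $N+1$ points of $\Csph(X)$. Apply Proposition \ref{prop:flow} to a partition on whose cells $\mu$ is constant. Then $\mu\circ R_0$ is invariant under $H_t$, but it is not continuous. We smooth it by averaging over widely separated scales.

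Let $\mathcal K\supset B$ be a compact subset of $\mathcal X$ containing all the intermediate points in \eqref{eq:hact}, for $k\leqslant n$ and $g_j\in K_n$. There is $u_0>0$ such that $R_{u_0}(y)$ is spherical for all $y\in\mathcal K$. Let $\mathcal K_2$ be the compact set of pairs $(y,H_ty)$ with both entries in $\mathcal K$.

\medskip
{\bf Choice of scales.} We claim that for each $u\in(0,u_0]$ there is $u'\in(0,u)$ with this property: if $(y,y')\in\mathcal K_2$ and no coordinate of $y$ or $y'$ lies in $(u',u]$, then $\mu(R_u(y))=\mu(R_u(y'))$.

Otherwise there are counterexamples $(y_j,y'_j)$ with $u'\to0$. Pass to a subsequence which converges to some $(y,y')\in\mathcal K_2$, and along which $R_u(y_j)$ and $R_u(y'_j)$ are constant. The coordinates which are at most $u$ tend to $0$, and the others do not. Hence $R_0(y)=R_u(y_j)$ and $R_0(y')=R_u(y'_j)$. This contradicts $\mu(R_0(y))=\mu(R_0(y'))$.

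\medskip
{\bf The maps $f_n$.} Iterating the claim gives $u_0>u_1>\dots>u_m>0$, where we take $m>4|S|n^2$. Let $\lambda$ be the mean of the uniform probability measures on the $m$ intervals $(u_{i+1},u_i]$. For $y\in\mathcal K$, put
$$f_n(y)=\int\mu(R_u(y))\,d\lambda(u).$$
This map is continuous because $\lambda$ has no atoms. Its values have at most $(|S|+1)(N+1)$ atoms. If $g\in K_n$ and $y,gy\in\mathcal K$, then $\Vert f_n(gy)-gf_n(y)\Vert\leqslant n^{-2}$.

If $(y,y')\in\mathcal K_2$, at most $2|S|$ of the intervals contain a coordinate of $y$ or $y'$. On the other intervals, the two integrands are constant and equal. So $\Vert f_n(y)-f_n(y')\Vert\leqslant4|S|/m\leqslant n^{-2}$. For $k\leqslant n$ and $g_j\in K_n$, the supremum in Theorem \ref{thm:crit} is therefore at most $2(n+1)n^{-2}$. Thus $\Gamma$ satisfies the conjecture relative to $\cF$.

\medskip
{\bf The groups in $\cF$.} We use the inheritance properties collected in \cite{BFL}. By the transitivity principle, it remains to treat a group $H\in\cF$. Let $H\to Q$ be onto, with locally finite kernel and $Q$ finitely generated virtually abelian. As $Q$ satisfies the conjecture, it suffices to treat the preimages of its virtually cyclic subgroups. Such a preimage is the fundamental group of a finite graph of locally finite groups. It is hence a directed colimit of fundamental groups of finite graphs of finite groups. These are CAT(0) groups, so they satisfy the conjecture \cite{BL,We}. Finally, the conjecture passes to directed colimits with arbitrary structure maps.
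\end{proof}

A minimal Kac--Moody group over a finite field acts with finite stabilisers on the product of its two locally finite buildings \cite{Re}, so the corollary applies to it.

\end{document}
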